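\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\VV}{\mathbb{V}}\newcommand{\LL}{\mathbb{L}}
\newcommand{\bG}{\mathbf{G}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\fs}{\mathfrak{s}}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}\newcommand{\fo}{\mathfrak{o}}\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
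\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem*{definition}{Definition}

\title{The Mumford--Tate conjecture and fields of definition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over a number field $K$.
If its $\ell$-adic monodromy groups are connected, we show that their weights and short roots are those of a Mumford--Tate group whose reflex field lies in $K$.
We deduce the Mumford--Tate conjecture for semistable abelian varieties over $\Q$, unless an irreducible constituent of the Tate module has dimension $2^a$ with $a\geq3$.
By a transcendence argument, we also prove the conjecture when the monodromy group is an even spin group whose two half-spin representations are interchanged by Galois.
\end{abstract}

\maketitle

\section{Introduction}

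Let $A$ be an abelian variety of dimension $g\geq1$ over a number field $K\subset\C$, with Mumford--Tate group $M$ and $\ell$-adic monodromy group $G_\ell$.
The Mumford--Tate conjecture predicts that $G_\ell^\circ=M_{\Q_\ell}$.
In this paper we prove new cases of it by making use of the field $K$.

We write $\End A$ for the geometric endomorphism ring.
A \emph{constituent} is an irreducible representation of $G_\ell^\circ$ occurring in $H_1(A,\bar\Q_\ell)$.
A geometrically simple factor of dimension $g'$, whose endomorphism algebra has dimension $m^2$ over a centre of degree $e$, has constituents of dimension $2g'/em$.

\begin{theorem}\label{thm:Q}
Suppose that $G_\ell$ is connected and that $\Q$ is the only totally real or CM subfield of $K$; this holds for every semistable abelian variety over $\Q$.
If no constituent has dimension $2^a$ with $a\geq3$, then the Mumford--Tate conjecture holds for $A$, and $M^{\mathrm{der}}$ is the derived group of the connected centraliser of $\End A$ in $\mathrm{Sp}_{2g}$.
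\end{theorem}

\begin{theorem}\label{thm:Z}
Suppose that $G_\ell$ is connected, $\End A=\Z$ and $g$ is not a power of~$2$.
Then $G_\ell=\mathrm{GSp}_{2g}$, unless one of the following holds:
\begin{enumerate}[(a)]
\item $2g$ is an $s$-th power with $s>1$, and $K$ contains a totally real field of degree~$s$;
\item $2g=\binom{2m}{m}$ with $m\geq3$, and $K$ contains an imaginary quadratic field.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:spin}
Let $K$ be arbitrary.
Suppose that for some $\ell$ the Lie algebra of $G_\ell$ over $\bar\Q_\ell$ is the sum of the scalars and $\mathfrak{so}_{2r}$, with $r\geq4$.
Suppose that the constituents are the two half-spin representations, and that some element of $\Gal(\bar K/K)$ interchanges them.
Then the Mumford--Tate conjecture holds for $A$.
\end{theorem}

Orr~\cite{Orr} bounded the ranks of $M$ and $G_\ell$ from below using a property which they share, that of having minuscule weights.
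This property does not settle the conjecture, because tensor products, exterior powers and spin representations give small groups with the same commutant as large ones.
Thus for $\End A=\Z$, Pink \cite[Theorem~5.14]{Pink} has to exclude $g=4,10,16,32,64,108,126,\dots$.
Further cases are known under hypotheses on $M$ (\cite[Theorem~5.15]{Pink}, \cite{Vasiu}) or on the toric rank of a bad reduction~\cite{GH}.
Theorems~\ref{thm:Q} and~\ref{thm:Z} show that most of the small groups cannot occur over small fields.
In Theorem~\ref{thm:spin} the small group does occur, and we must construct the Hodge classes which it predicts.

The first two theorems are consequences of the following one.
In a simply laced simple root system we regard all roots as short.

\begin{theorem}\label{thm:reflex}
Suppose that $G_\ell$ is connected.
There is a complex abelian variety whose Mumford--Tate group $G$ has the following properties.
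\begin{enumerate}[(i)]
\item The reflex field, that is, the field of definition of the conjugacy class of the Hodge cocharacter, is contained in $K$.
\item For every $\ell$, there is an isomorphism between the character groups of maximal tori of $G_\ell$ and $G$ which matches up the weight sets of the constituents, matches up the short roots, and sends roots of $G_\ell$ to roots of $G$.
\item If all the $G_\ell$ are simply laced, then $G_\ell\cong G_{\Q_\ell}$ for almost all $\ell$.
\end{enumerate}
\end{theorem}

The closest earlier result is Pink's $\Q$-model of $G_\ell$ for $\End A=\Z$ and $\ell$ in a set of density one \cite[Theorem~5.13]{Pink}; see also Noot's study of fourfolds~\cite{Noot}.
The new points are (i) and the absence of a condition on $\End A$.

\begin{corollary}\label{cor:rank}
\begin{enumerate}[(i)]
\item If $\End A\otimes\Q$ is a field, then $\rk G_\ell$ is the rank of the Mumford--Tate group of a simple CM abelian variety of dimension $g$.
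\item Suppose that $G_\ell$ is connected, $\End A$ is commutative, $K$ has a real place and no constituent has dimension divisible by $8$. Then
$\rk G_\ell\geq\frac13(2g)^{1/[K:\Q]}$.
\end{enumerate}
\end{corollary}

By (i), Dodson's bounds~\cite{Dodson} extend beyond the CM case, as suggested in~\cite{Orr}.
Part (ii) should be compared with Orr's bound $\log_2g+2$.

We do not prove the conjecture in general.
In particular we leave open exterior powers over fields containing a CM field, and half-spin representations which are not interchanged by Galois.

The Kummer theory in our proof is in the spirit of Khare's work on compatible systems of characters~\cite{Khare}.
The proof of Theorem~\ref{thm:spin} adapts the determinant method \cite{BP,HB}, Philippon's zero estimate~\cite{Phil} and the use of Hecke correspondences by Edixhoven and Yafaev~\cite{EY}.
It also borrows two ideas from K3 surfaces: a Frobenius of determinant $-1$ forces an extra algebraic class~\cite{CEJ}, and one may enlarge the lattice as in Charles's version of Zarhin's trick~\cite{Charles}.

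Section~\ref{sec:def} collects known results and attaches a root system to a Frobenius element.
We prove Theorem~\ref{thm:reflex} in section~\ref{sec:reflex} and draw its consequences in section~\ref{sec:factors}.
Sections~\ref{sec:rank} and~\ref{sec:degree} prove Theorem~\ref{thm:spin}, and section~\ref{sec:ex} gives examples.

\section{Frobenius tori and root systems: Definitions}\label{sec:def}

\subsection*{The $\ell$-adic monodromy group}
We use the following facts.
\begin{enumerate}[(F1)]
\item $G_\ell^\circ$ is reductive, contains the homotheties and is contained in $M_{\Q_\ell}$. Both groups have commutant $\End A\otimes\Q_\ell$ (Faltings, Bogomolov, Deligne; see~\cite{Pink}).
\item The rank of $G_\ell$ and the kernel of $\Gal(\bar K/K)\to G_\ell/G_\ell^\circ$ are independent of $\ell$ (Serre; see~\cite{LP97}).
\item The simple factors of $G_\ell^\circ$ are classical and the constituents are minuscule \cite[Corollary~5.11]{Pink}. In particular distinct constituents have disjoint weights.
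\item The connected centres of $G_\ell^\circ$ and $M_{\Q_\ell}$ agree \cite[Theorem~1.3.1]{Vasiu}, and the conjecture for one $\ell$ implies it for all $\ell$ \cite[Theorem~4.3]{LP95}.
\end{enumerate}

\subsection*{Frobenius tori}
Until the end of section~\ref{sec:factors}, $G_\ell$ is connected.
Let $v\mid p$ be a place of good reduction, $\pi$ the Frobenius endomorphism, $\Omega\subset\bar\Q^\times$ its set of eigenvalues and $X$ the group generated by $\Omega$.
Call $v$ \emph{generic} if $X$ is free of rank $\rk G_\ell$.
Generic places have density one (Serre; see~\cite{LP97}).
For such a place, let $T$ be the $\Q$-torus with character group $X$, and $Y$ its cocharacter group.
Then $\pi\in T(\Q)$, and for $\ell\neq p$ the Frobenius element generates a maximal torus of $G_\ell$ isomorphic to $T_{\Q_\ell}$.

We need the same for $\ell=p$.
For large $p$ the closure $\mathcal G_p$ of $G_p$ in $\mathrm{GL}(T_pA)$ is reductive \cite[Théorème~1]{Win}.
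If also $K_v=\Q_p$, then by \cite[Corollary~1.4.3]{Kisin} there is an isomorphism from $T_pA$ to the Dieudonné module of the reduction which takes the tensors defining $\mathcal G_p$, and the endomorphisms of $A$, to their crystalline realisations.
So $\pi$ gives an element
\begin{equation}\label{eq:b}
b\in G_p(\Q_p),\qquad p\,T_pA\subset b\,T_pA\subset T_pA,
\end{equation}
which generates a maximal torus isomorphic to $T_{\Q_p}$.
We assume from now on that $v$ is generic, $p$ is large and $K_v=\Q_p$.

Each embedding $\iota:\bar\Q\to\bar\Q_\ell$, for any $\ell$, thus gives a root system $\Phi_\iota\subset X$ and a partition of $\Omega$ into the weight sets $\Omega_\tau$ of the constituents.
The partition is independent of $\iota$, hence Galois-stable.
Indeed by (F3) the centre $Z$ of $\End A\otimes\Q$ lies in $\Q[\pi]$, and two eigenvalues are in the same part if and only if they induce the same homomorphism $Z\to\bar\Q$.

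\begin{definition}
A root system in $X$ (with its coroots) is \emph{admissible} if its simple factors are classical and each $\Omega_\tau$ is a Weyl orbit of minuscule weights.
\end{definition}

\begin{lemma}\label{lem:adm}
All admissible root systems have the same short roots.
There are finitely many of them, and any non-empty collection is contained in a smallest one.
\end{lemma}

\begin{proof}
The Weyl group preserves the form $\sum_{\omega\in\Omega}\omega^2$ on $Y$, so the roots determine the coroots.
The convex hull of $\Omega_\tau$ is a product of minuscule polytopes.
The edge vectors of a minuscule polytope are the conjugates of the simple root dual to the highest weight, that is, the short roots.
Hence the system $\Phi_0$ of short roots is determined by the $\Omega_\tau$.

Passing to short roots replaces $B_r$ by $A_1^r$ and $C_r$ ($r\geq3$) by $D_r$.
So an admissible system is specified by two choices.
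The first is a partition of the factors $A_1$ of $\Phi_0$ into blocks, the members of a block acting on the same constituents.
The second is a set of factors $D_r$, each acting only through one vector representation.
All such choices give admissible systems, and we may take joins of partitions and unions of sets.
\end{proof}

Let $\Phi$ be the smallest admissible system containing every $\Phi_\iota$.
It is Galois-stable.
Let $W$ be its Weyl group and $\Lambda$ the quotient of $Y$ by its coroots.

Say that $\mu\in Y$ \emph{has weights $0,1$} if $\langle\omega,\mu\rangle\in\{0,1\}$ for all $\omega\in\Omega$.
There are finitely many such $\mu$.
They are minuscule, so $W\mu$ is determined by the class $[\mu]\in\Lambda$.
For each constituent, at most one simple factor is non-trivial both for the constituent and for $\mu$.

\section{Bound for the reflex field}\label{sec:reflex}

In this section we prove Theorem~\ref{thm:reflex}.
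The Hodge cocharacter will come from \eqref{eq:b}.
We control its field of definition by computing a Kummer class of $\pi$ in two ways: at $p$ directly, and at other primes by class field theory over $K$.

\begin{proposition}\label{prop:mu}
For a suitable place $v$, there is $\mu\in Y$ of weights $0,1$ such that $W\mu$ is stable under $\Gal(\bar\Q/K)$ and the $\Gal(\bar\Q/\Q)$-conjugates of $W\mu$ span $Y\otimes\Q$.
\end{proposition}

\begin{proof}
The isomorphism class of $(X,\{\Omega_\tau\})$ does not depend on $v$.
So we can first fix $n$ such that, for every admissible system, distinct classes in $\Lambda$ of cocharacters of weights $0,1$ remain distinct modulo $n$.
Then choose $v$ generic of degree one, with $p$ large, and generated by an element $x\in K$ which is an $n$-th power at all infinite places and places of bad reduction.
This is possible because the last condition holds for all primes in the trivial class of a ray class group.

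\emph{The cocharacter.}
Fix $\iota:\bar\Q\to\bar\Q_p$ inducing $v$.
By the Cartan decomposition, $b$ lies in $\mathcal G_p(\Z_p^{\mathrm{nr}})\,\mu(p)\,\mathcal G_p(\Z_p^{\mathrm{nr}})$ for some cocharacter $\mu$, which has weights $0,1$ by \eqref{eq:b}.
We also write $\mu$ for a conjugate lying in $Y$.

Let $\nu\in Y\otimes\Q$ be the function $\ord_p\circ\,\iota$ on $X$.
It agrees with $\mu$ on characters of $G_p$.
It vanishes on the roots of each simple factor of $G_p$ on which $\mu$ is trivial, because $b$ is bounded in that factor.
Hence $\nu$ lies in the span of $W\mu$.
An element of $X$ killed by all Galois conjugates of $\nu$ is a unit all of whose absolute values are equal.
It is therefore a root of unity, and so trivial.
This proves the spanning assertion.

\emph{The Kummer class.}
Let $c\in H^1(\Q,\Lambda\otimes\mu_n)$ be the image of $\pi$ under the Kummer map $T(\Q)\to H^1(\Q,Y\otimes\mu_n)$.
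For any $\ell$, the sublattice of $Y$ generated by $nY$ and the coroots of $G_\ell$ defines a central isogeny onto $G_\ell$ with kernel $\pi_1(G_\ell)\otimes\mu_n$.
Since $\Lambda$ is a quotient of $\pi_1(G_\ell)$, the connecting map gives a continuous homomorphism
\[ \partial_\ell:G_\ell(\Q_\ell)\to H^1(\Q_\ell,\Lambda\otimes\mu_n) \]
which sends $\pi$ to the localisation of $c$.

Let $L$ be the smallest Galois number field which contains $K(\mu_n)$ and splits $\Lambda$.
It is unramified at $p$, because $G_p$ is unramified and so inertia acts on $Y$ through $W$.
We view $c$ as a Galois-invariant element of $\Lambda\otimes L^\times/L^{\times n}$.
Let $\fP$ be the prime of $L$ given by $\iota$.
As $p\nmid n$, the isogeny extends to a finite étale cover of $\mathcal G_p$.
So over $\Q_p^{\mathrm{nr}}$ the connecting map kills $\mathcal G_p(\Z_p^{\mathrm{nr}})$, and
\begin{equation}\label{eq:ord}
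\ord_\fP(c)=[\mu]\quad\text{in }\Lambda/n\Lambda.
\end{equation}

\emph{Reciprocity.}
Let $L'$ be generated over $L$ by the $n$-th roots of $\sigma x$, for all embeddings $\sigma:K\to L$.
Let $\ell\neq p$ split completely in $L'$.
Composing the Galois representation with $\partial_\ell$ gives an abelian character of $\Gal(\bar K/K)$, killed by $n$ and unramified away from $\ell$ and the bad places.
Apply Artin reciprocity to the principal idèle $x$.
It is an $n$-th power at all places which are infinite, bad or above $\ell$, and a unit at all other places except $v$.
Hence $\partial_\ell(\pi)=0$.

By Chebotarev's theorem, $c$ vanishes over $L'$.
So for every $\chi:\Lambda\to\Z/n\Z$, the class $\chi(c)\in L^\times/L^{\times n}$ is a product of powers of the $\sigma x$.
Since $v$ has degree one, at any prime of $L$ above $v$ the valuation of $\sigma x$ is $1$ if $\sigma$ is the inclusion and $0$ otherwise.
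Hence $c$ has the same valuation at all these primes.
For $\gamma\in\Gal(L/K)$ we get
\[ \gamma[\mu]=\ord_{\gamma\fP}(c)=\ord_\fP(c)=[\mu]\quad\text{in }\Lambda/n\Lambda. \]
By the choice of $n$, the orbit $W\mu$ is stable under $\Gal(\bar\Q/K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reflex}]
Let $G^*$ be the quasi-split $\Q$-group attached to $(X,\Phi)$ with its Galois action.
Complex conjugation sends an eigenvalue $\omega$ to $p/\omega$.
So it acts by $-1$ on $\Phi$, and $w=\mu+\bar\mu$ is the cocharacter of homotheties.

There is an inner form of $G^*_\R$ containing $T_\R$ in which a root $\alpha$ is compact exactly when $\langle\alpha,\mu\rangle=0$.
It comes from an inner form $G$ of $G^*$, because $H^1(\Q,G^{*\mathrm{ad}})\to H^1(\R,G^{*\mathrm{ad}})$ is surjective \cite[Proposition~6.17]{PlR}.
Put $h(z)=\mu(z)\bar\mu(\bar z)$.
Then $\Ad h(i)$ is a Cartan involution of $G_\R/w(\mathbb G_m)$.

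Some multiple of the sum of the representations with weights $\Omega_\tau$ is defined over $\Q$.
Each $G(\R)$-conjugate of $h$ makes it a polarisable Hodge structure of type $\{(-1,0),(0,-1)\}$ \cite[\S1.1]{Del}.
For a very general conjugate, the Mumford--Tate group is the smallest normal $\Q$-subgroup of $G$ containing the image of $\mu$.
By Proposition~\ref{prop:mu} this is $G$, and (i) holds.

Lemma~\ref{lem:adm} gives (ii).
In case (iii) we have $\Phi_\iota=\Phi$ for all $\iota$.
So $G_\ell$ and $G_{\Q_\ell}$ are inner forms of each other, and both are quasi-split for large $\ell$.
\end{proof}

\section{Bound for the number of simple factors}\label{sec:factors}

We keep $G$ and $\mu$ as above and let $E\subset K$ be the reflex field.
It lies in $\Q(\Omega)$, so it is totally real or CM.
By a \emph{proper exterior power} we mean the representation $\bigwedge^k$ of $A_r$ with $2\leq k\leq r-1$.

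\begin{lemma}\label{lem:factors}
At most $[E:\Q]$ simple factors of $G_{\bar\Q}$ act on any one constituent.
If $E$ is totally real, no simple factor acts through a proper exterior power.
\end{lemma}

\begin{proof}
The orbit $W\mu$ has $[E:\Q]$ Galois conjugates, and each simple factor is non-trivial for one of them.
This gives the first claim.
A cocharacter of $A_r$ with exactly two weights on a proper exterior power is of type $\varpi_1^\vee$ or $\varpi_r^\vee$.
Complex conjugation interchanges these, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
If $A$ is semistable over $\Q$, then inertia at primes other than $\ell$ acts unipotently.
By (F2) the group $G_\ell/G_\ell^\circ$ then corresponds to an unramified extension of $\Q$, so it is trivial.

Under the hypotheses of the theorem $E=\Q$.
So $W\mu$ spans $Y\otimes\Q$, and the connected centre of $G$ consists of homotheties.
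No constituent is a character, since $\mu$ and $\bar\mu$ would both have weight $\frac12$ on it.
By Lemma~\ref{lem:factors}, exactly one simple factor acts on each constituent, and not through a proper exterior power.
The condition on dimensions excludes $B_r$ for $r\geq3$, $D_4$ and half-spin representations.
What remains are standard representations and their duals.
Two constituents which share a simple factor are therefore equal or dual, up to homotheties.

The group $G_\ell$ has the same short roots.
So its derived Lie algebra is a direct sum with one summand $\mathfrak{sl}$ for each dual pair of constituents and one summand $\mathfrak{sp}$ or $\mathfrak{so}$ for each self-dual constituent.
This is the derived algebra of the centraliser of $\End A$ in $\mathfrak{sp}_{2g}$, which contains that of $M$.
Now apply (F4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
There is one constituent, so $\mu$ is non-trivial on just one simple factor.
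Hence Galois permutes the $s$ simple factors transitively, and $2g$ is an $s$-th power.
The field of definition of that factor is totally real of degree $s$ and lies in $E$.
If $s>1$ we are in case (a).

Let $s=1$.
The constituent is self-dual and its dimension is not a power of $2$.
If it has the weights of the standard representation of $C_g$, then $G_\ell=\mathrm{GSp}_{2g}$.
Otherwise it is $\bigwedge^m$ of $A_{2m-1}$ with $m\geq3$.
Then there are two possibilities for $W\mu$, interchanged by complex conjugation, so $E$ is imaginary quadratic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
In both parts $|\Omega|=2g$.

(i) Extend $K$ so that $G_\ell$ is connected.
By~\cite{PrR}, $G$ has a maximal $\Q$-torus $T'$ which contains a conjugate of $h$ and whose Galois group contains the Weyl group.
Then Galois is transitive on the $2g$ weights, and $\mu$ defines a CM type on them.
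Its Mumford--Tate group is $T'$ by Proposition~\ref{prop:mu}.
The type is primitive because the weights are distinct.

(ii) Here $E$ is totally real, so only standard representations and their duals occur.
A simple factor of rank $r$ thus has at most $3r$ non-zero weights.
Consider $\omega\in\Omega$ as a function on one Galois conjugate of $W\mu$.
It is either constant, or determined by its restriction to a single simple factor.
So there are at most $2+3(\rk G-1)$ possibilities.
These functions together determine $\omega$, so $2g\leq(3\rk G)^{[E:\Q]}$.
\end{proof}

\section{Bound for the rank of a Hecke orbit}\label{sec:rank}

In this section and the next we prove Theorem~\ref{thm:spin}, and we release the notation of sections~\ref{sec:reflex} and~\ref{sec:factors}.
We construct a large set of isogenous abelian varieties with far fewer distinct reductions at one place.
It follows that they impose few conditions on modular forms.
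In section~\ref{sec:degree} we show that this must be explained by a subvariety, whose monodromy supplies the required Hodge structure.

\subsection{An endomorphism of the reduction}

Let $E$ be a CM field containing $i$, with maximal real subfield $F$, and let $\lambda$ be the place given by a fixed embedding $\bar\Q\to\bar\Q_\ell$.
We may enlarge $E$ freely.
In particular we assume that it splits $\End A\otimes\Q$, that $\lambda$ is split over $F$ and that $E_\lambda=F_\lambda$ is as large as we need.
Let $\fs\cong\mathfrak{so}_n$, $n=2r$, be the derived Lie algebra of $G_\ell$ over $E_\lambda$, and $\fm$ the Lie algebra of $M$.
Adjoints are taken for a polarisation of $A$ and complex conjugation on $E$.

\begin{lemma}\label{lem:u}
There are a sub-Hodge structure $V=V^+\oplus V^-$ of $H_1(A,\Q)\otimes E$, stable under $E$, a place $v\nmid\ell$ with good geometric reduction $\bar A$, and a subspace $U\subset\End V_\lambda$ such that:
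\begin{enumerate}[(i)]
\item $V_\lambda^\pm$ are the two half-spin representations of $\fs$;
\item $U$ has a basis $u_1,\dots,u_n$ of anticommuting involutions which interchange $V_\lambda^\pm$, and $\fs=[U,U]$;
\item $u_1$ is induced by a self-adjoint element of $\End\bar A\otimes E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut out $V^+$ by an idempotent of $\End A\otimes E$.
Let $e$ be the order of $G_\ell/G_\ell^\circ$, which is even.
A semisimple $\pi\in G_\ell$ which interchanges the constituents acts on $\fs$ as conjugation by an element $xt$ of the Clifford algebra.
Here $x$ is a unit vector, and $t$ lies in a maximal torus of a subgroup $\Spin_{n-2}$ commuting with $x$.
This torus has distinct weights on $V_\lambda^+$.
So by Chebotarev's theorem we can take $\pi$ to be the Frobenius at a place $v$, such that $\pi^e$ has distinct eigenvalues on $V_\lambda^+$.

On $V^+_\lambda$ we have $\pi^e=\zeta(Nv)^{e/2}t^e$ for a root of unity $\zeta$.
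Hence $t$ is a combination of the spectral projectors of $\pi^e$, and its coefficients are algebraic numbers all of whose conjugates have absolute value $1$.
We may assume that they, and $(Nv)^{1/2}$, lie in $E$.
The projectors are self-adjoint, so $t$ is unitary.

Put $V^-=\pi V^+$; it is cut out by an idempotent because $\pi$ normalises $\End A$.
The map $u^+=(Nv)^{-1/2}\pi t^{-1}:V_\lambda^+\to V_\lambda^-$ is unitary and comes from $\End\bar A\otimes E$.
It intertwines $y\in\fs$ with $xyx^{-1}$.
So we can identify $V_\lambda$ with the Clifford module in such a way that $x$ acts as $u^++(u^+)^{-1}$.
Take $U$ to be the space of Clifford vectors and $u_1=x$.
\end{proof}

\subsection{A larger spin group}

Fix an odd $m\geq2n^2$.
Let $S$ be a positive definite Hermitian $E$-space of dimension $2^{(m-1)/2}$ with anticommuting self-adjoint involutions $w_1,\dots,w_m$.
Let $U'$ be their $F$-span.
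Put $\VV=V\otimes_ES$, a polarised Hodge structure, and let $\bG$ be its special unitary group over $F$.
Thus $\bG_\lambda=\bG(F_\lambda)=\mathrm{SL}(\VV_\lambda)$.

The operators $iu\otimes w$ generate the spin representation of
\[ H=\Spin(U\oplus U'_\lambda)\subset\bG_\lambda,\qquad
\fh=(\fs\otimes1)\oplus(U\otimes U')\oplus\fo_\lambda, \]
where $\fo=1\otimes[U',U']$.
We use two totally definite groups over $F$ whose $F_\lambda$-points lie in $H$:
\[ O=\Spin(U'),\qquad I=\Spin(Fu_1\oplus U'). \]
The group $O(F)\subset\bG(F)$ preserves the Hodge structure.
By Lemma~\ref{lem:u}, $I(F)$ acts on the reduction by quasi-isogenies preserving the polarisation.

Choose a self-dual lattice $\LL\subset\VV$ whose $\ell$-adic completion is the sum of its intersections with $\VV_\lambda$, $\VV_{\bar\lambda}$ and their orthogonal complement.
For $g\in\bG_\lambda$, let $A'_g$ be the principally polarised abelian variety given by $g\LL$.
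Put $\cK_0=\mathrm{SL}(\LL_\lambda)$ and $\cK_H=H\cap\cK_0$.
Let $\varpi$ be a uniformiser at $\lambda$ and $q=|\varpi|^{-1}$ the size of the residue field.
Fix a $\cK_H$-stable lattice in $U\oplus U'_\lambda$, and for its operator norm put
\[ B_t=\{h\in H:\|h^{\pm1}\|\leq q^t\}. \]

Let $\cK_j\subset\cK_0$ consist of the elements which are scalar modulo $\varpi^j$.
Take a basis $(e_a)$ of $\LL_\lambda$ and a finite set $\mathcal A$ of $\cK_0$-conjugates of $\mathrm{diag}(\varpi^{-1},\varpi,1,\dots,1)$ whose first eigenvectors include all $e_a$ and $e_a+e_b$.
Put
\[ \mathcal L_j=\{a^i:a\in\mathcal A,\ 0\leq i\leq j\},\qquad
\cK_{(j)}=\bigcap_{g\in\mathcal L_j}g\cK_0g^{-1}. \]
Then $\cK_{2j}\subset\cK_{(j)}\subset\cK_j$.

Let $N$ be a large integer prime to $\ell$ and $v$.
Let $\Gamma\subset\bG(F)$ consist of the elements which preserve $\LL$ away from $\lambda,\bar\lambda$ and are congruent to $1$ modulo $N$.
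Let $\cD$ be the symmetric domain of $\bG$, of dimension $d$, and $z_0\in\cD$ the given Hodge structure.
Put
\[ \Sh_\cK=\Gamma\backslash(\cD\times\bG_\lambda/\cK),\qquad\Sh=\Sh_{\cK_0}. \]
These are smooth varieties, connected by strong approximation.

An endomorphism of a polarised abelian variety which is divisible by $N$ and has operator norm less than $N$ is zero.
So for $N$ large the level structure determines the action of $E$, and $\Sh$ is a closed subvariety of the Siegel variety of level $N$.
For the same reason, for $a\in\mathcal A$ and $k\in\cK_0$, the point $[z,gka]\in\Sh$ determines the coset $ka\cK_0$ once $(z,g)$ is given.

Choose Siegel modular forms $f_1,f_2,\dots$ of level $N$ and one weight, finite in number, which embed the Satake compactification and generate the forms of all multiples of that weight.
A \emph{form of degree $k$} on $\Sh_\cK$ is a holomorphic section of the pull-back of $\mathcal O(1)^{\otimes k}$.
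Forms are algebraic by Koecher's principle, and right translation by $\bG_\lambda$ preserves their degree.

Enlarge $K$ so that $A'_1$, its level structure and the $f_i$ are defined over $K$, and so that each $\sigma\in\Gal(\bar K/K)$ acts on $\VV_\lambda$ as a scalar times an element $\sigma_H\in\cK_H$.
Scale the $f_i$ to be integral at $v$, and choose a top differential form on $A'_1$ which is a generator at $v$.
The values $f_i(z_0,g)=f_i(A'_g)$ are then algebraic numbers, and
\begin{equation}\label{eq:gal}
\sigma f_i(z_0,g)=f_i(z_0,\sigma_Hg).
\end{equation}
From now on $c$ denotes various constants depending only on the data fixed so far.

\subsection{Counting points and their reductions}

Put $\alpha=(n-1)(m+n)$.
Let $\Gamma_I\subset I(F)$ be a torsion-free congruence subgroup, with no condition at $\lambda$, whose elements induce isomorphisms from the reduction of $A'_g$ to that of $A'_{\gamma g}$ respecting level structures.
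It is a cocompact lattice in $I(F_\lambda)$.

\begin{lemma}\label{lem:count}
\begin{enumerate}[(i)]
\item $B_t$ meets $O(q^{\alpha t})$ double cosets in $\Gamma_I\backslash H/\cK_H$.
\item If $s$ and $j/s$ are large, the image of $\{z_0\}\times B_s$ in $\Sh_{\cK_H\cK_j}$ has $\gg q^{(\alpha+2)s}$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The number is bounded by a constant times the volume of the image of $B_t$ in $I(F_\lambda)\backslash H$.
The map $h\mapsto(h^{-1}u_2,\dots,h^{-1}u_n)$ identifies this quotient with an open set of orthonormal frames $x$.
Its invariant measure is obtained from Lebesgue measure on $(n-1)$-tuples of vectors by thickening $x$ to $x(1+y)$, with $y$ a small symmetric matrix.
The thickened frames lie in a ball of radius $O(q^t)$ in a space of dimension $\alpha$.

(ii) Suppose that $\gamma\in\Gamma$ identifies two of the points.
Then $\gamma$ fixes $z_0$, so it commutes with $\fm$ and $\fs$.
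Also $\gamma\in B_s\cK_jB_s$, so $\Ad\gamma$ maps the unit ball of $\fh$ to within $q^{cs-j}$ of $\fh$.
The centraliser of $\fs$ in $\fh$ is $\fo_\lambda$.
Hence for $y$ in a fixed $F$-basis of $\fo$, the class of $\Ad(\gamma)y$ modulo $\fo$ is $O(q^{cs-j})$ at $\lambda$.
It is bounded at infinite places and has bounded denominators elsewhere, so it is zero by the product formula.

Thus $\gamma$ normalises $\fo$.
As $m$ is odd, $\gamma$ is the product of an element of $O(\bar F)$ and scalars $a_\pm$ on $V^\pm$.
Applying $\Ad\gamma$ to $u_1\otimes w_1$ shows that $|a_+/a_--a_-/a_+|$ is small, so $|a_+|=|a_-|$.
The elements of $\bG_\lambda$ of this shape form a group in which $O(F_\lambda)$ is cocompact.
So $\gamma$ lies in a fixed group containing $\Gamma_O=\Gamma\cap O(F)$ with finite index.
Since $H\cap\cK_H\cK_j=\cK_H$, it suffices to count double cosets in $\Gamma_O\backslash H/\cK_H$ which meet $B_s$.

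Let $s'$ be even.
Let $h\in H$ multiply $u_a\pm iw_a$ by $\varpi^{\mp s'}$ for $a\leq n$ and fix the other $w_a$.
An element $o\in O(F_\lambda)\cap h\cK_Hh^{-1}$ fixes the $u_a$.
Applying $o-1$ to the vectors $\varpi^{-s'}(u_a+iw_a)$ and to the other $w_a$, we see that $o$ is bounded and fixes $w_1,\dots,w_n$ modulo $\varpi^{s'-c}$.
So this subgroup has volume $O(q^{-\beta s'})$, where $\beta=nm-n(n+1)/2\geq\alpha+2$.
Hence $O(F_\lambda)h\cK_H$ contains $\gg q^{\beta s'}$ double cosets.
They all meet $B_{s'+c}$ because $\Gamma_O$ is cocompact.
\end{proof}

\subsection{The determinant}

Let $R(t,j,k)$ be the rank of the map which evaluates forms of degree $k$ on $\Sh_{\cK_{(j)}}$ at the points $(z_0,h)$, $h\in B_t$.

\begin{proposition}\label{prop:rank}
For fixed $k$ and $j\geq t\geq2$,
\[ R(t,j,k)\leq j^{c}\,[\cK_H:H\cap\cK_{(j)}]\,q^{\alpha t}. \]
\end{proposition}

\begin{proof}
Write $f^g$ for the right translate of $f$ by $g$.
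We first claim that there is a form $D$ of degree $O(j)$, non-zero at our points, whose product with any form on $\Sh_{\cK_{(j)}}$ is a polynomial in the $f_i^g$, $g\in\mathcal L_j$.

For $j=0$, take a general element of bounded degree in the conductor of $\C[f_i]$.
Now adjoin the elements of $\mathcal L_j$ one at a time.
The step from $g$ to $ga$ is a component of the pull-back of the étale cover $\Sh_{\cK_0\cap a\cK_0a^{-1}}\to\Sh$.
A general linear combination $y$ of the $f_i^{ga}$ separates the relevant fibres.
Let $P$ be its characteristic polynomial and write $P(T)/(T-y)=\sum b_iT^i$.
For any form $f$ upstairs, extended by zero to the other components,
\[ P'(y)f=\sum\operatorname{Tr}(fb_i)\,y^i. \]
So we multiply $D$ by $P'(y)$, and the claim follows.

Hence there is a non-zero determinant of size $R=R(t,j,k)$, whose columns are monomials of degree $O(j)$ in the $f_i^g$ and whose rows are indexed by elements of $B_t$.
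We apply the product formula to it.

If $a$ is bounded, $f_i(z_0,ga)$ satisfies a fixed homogeneous monic equation over $K[f_1(z_0,g),f_2(z_0,g),\dots]$, namely its characteristic polynomial for a Hecke correspondence on the Siegel variety.
Elements of $B_t\mathcal L_j$ are products of $O(j)$ bounded elements.
So above each place $w$ of $K$ the entries are at most $C_w^{j^2}$, where $C_w=1$ for almost all $w$.
Since $\log R=O(j)$, the total contribution of these bounds is $O(Rj^2)$.

Now work at the chosen place of $\bar K$ above $v$.
Group the rows according to their class in $\Gamma_I\backslash H/(H\cap\cK_{(j)})$.
By Lemma~\ref{lem:count} there are at most $Q=c[\cK_H:H\cap\cK_{(j)}]q^{\alpha t}$ groups.
Within a group, the diagrams of quasi-isogenies $(A'_h\to A'_{hg})_{g\in\mathcal L_j}$ have isomorphic reductions.
These quasi-isogenies are prime to $v$, so they extend uniquely over the deformation space of the reduction of $A'_h$.
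This space is smooth, of some fixed dimension $e$.
Therefore, up to units, the rows in a group are the values of one vector of integral power series in $e$ variables, at points with coordinates in the maximal ideal of $K_v^{\mathrm{nr}}$.

By Taylor expansion, a minor using $\rho$ rows of one group has valuation at least $c^{-1}\rho^{1+1/e}-\rho$.
By Laplace expansion and convexity, the whole determinant has valuation at least $c^{-1}R(R/Q)^{1/e}-R$.
The same holds at every place above $v$, by \eqref{eq:gal} and the equality $\sigma_HB_t=B_t$.
The product formula gives $(R/Q)^{1/e}=O(j^2)$.
\end{proof}

\section{Bound for the degree of a subvariety}\label{sec:degree}

We measure volumes using the invariant Chern form of $\mathcal O(1)$.
The volume of a subvariety of $\Sh_\cK$ is then its degree~\cite{Mum}.

\subsection{A zero estimate}

\begin{lemma}\label{lem:interp}
There is an integer $c_0\geq1$, independent of $\cK$ and $k$, with the following property.
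If $\xi$ is an isolated common zero of forms $s_i$ of degree $k$ on $\Sh_\cK$, then some form of degree $dk+c_0$ is non-zero at $\xi$ and vanishes at every other common zero.
\end{lemma}

\begin{proof}
Put $\varphi=d\log\sum\|s_i\|^2$.
For suitable $c_0$, the tensor product of $\mathcal O(dk+c_0)$ and the anticanonical bundle, weighted by $e^{-\varphi}$, has curvature at least the complete invariant Kähler form.
Cut off a local section which is non-zero at $\xi$, and correct it to a holomorphic section using the $L^2$ estimate for $\bar\partial$ \cite{Dem}.
The correction vanishes at every common zero, because $e^{-\varphi}$ is not integrable there.
\end{proof}

\begin{proposition}\label{prop:zero}
For each large $t$ there are integers $s\asymp t$ and $j\asymp t^2$, and an irreducible component $\cY\ni z_0$ of the preimage in $\cD$ of a subvariety of $\Sh$, such that the image of $\cY\times B_s$ in $\Sh_{\cK_H\cK_j}$ has volume at most $t^cq^{(\alpha+1)s}$.
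\end{proposition}

\begin{proof}
Let $Z(t,j,k)\subset\cD\times\bG_\lambda$ be the common zero set of the forms of degree $k$ and level $\cK_{(j)}$ which vanish on $\{z_0\}\times B_t$.
It increases with $t$ and decreases with $j$ and $k$.
Translating forms shows that
\begin{equation}\label{eq:transl}
Z(t,j',k)\,h\subset Z(t+s,j,k)\qquad\text{if }h\in B_s\text{ and }j'\geq2j+cs.
\end{equation}
For $0\leq i\leq d+1$ put $t_i=(1+2\alpha)^it$ and $j_i=9^{d+1-i}t^2$.
Put $k_{d+1}=1$ and $k_i=dk_{i+1}+c_0$.
The sets $Z_i=Z(t_i,j_i,k_i)$ increase.
So for some $i$, $Z_i$ and $Z_{i+1}$ have the same dimension $e$ at $(z_0,1)$.
Let $\cY\times\{1\}$ be a component of $Z_i$ of dimension $e$ through this point, and put $s=\alpha t_i$ and $j=3j_{i+1}$.

For $h\in B_s$, \eqref{eq:transl} gives
\[ \cY\times\{h\}\subset Z(t_i+s,j,k_i)\subset Z(t_i+s,j,k_{i+1})\subset Z_{i+1}h. \]
Hence $\cY\times\{h\}$ is a component of $Z(t_i+s,j,k_{i+1})$, and in particular its image is algebraic.

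Cut the image of $\cY\times B_s$ in $\Sh_{\cK_{(j)}}$ by $e$ general linear forms in the $f_i$.
The number of points obtained is its volume.
They are isolated zeros of a system of forms of degree $k_{i+1}$, so by Lemma~\ref{lem:interp} they impose independent conditions in degree $k_i$.
They also lie in $Z(t_i+s,j,k_i)$, so there are at most $R(t_i+s,j,k_i)$ of them.

Since $B_s\cK_H=B_s$, passing to level $\cK_H\cK_j$ divides the volume by at least $[\cK_H:H\cap\cK_{(j)}]$.
Now apply Proposition~\ref{prop:rank}, noting that $\alpha(t_i+s)=(\alpha+1)s$.
\end{proof}

\subsection{The stabiliser of the subvariety}

Let $\Delta\subset\Gamma$ be the stabiliser of $\cY$.
Then $\Delta\cap\cK_0$ is the monodromy group of the smooth locus of its image in $\Sh$.
Let $P$ be the identity component of the Zariski closure of this group over $\Q$, and $\fp$ its Lie algebra.
By \cite{And} and \cite[\S3]{Moo}, $P$ is semisimple, it is normalised by the generic Mumford--Tate group of $\cY$ and hence by $M$, and $\cY$ lies in the Hermitian symmetric domain $\cD_P=P(\R)^+z_0$.
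The group $\Delta$ commensurates $\Delta\cap\cK_0$, so it normalises $P$.

\begin{lemma}\label{lem:unbounded}
For large $t$, some $\delta\in\Delta$ has an eigenvalue on $\fp$ which is not an algebraic integer.
\end{lemma}

\begin{proof}
Suppose not.
The $\Delta$-stable subspaces of $\fp$ are ideals, so the action is semisimple.
Having integral traces, it preserves a lattice.
So a subgroup of bounded index in $\Delta$ maps into a neat arithmetic subgroup of $P^{\mathrm{ad}}$.

The action of $\Delta$ on $\cD_P$ factors through its action on $\fp$.
The image of $\cY$ in the neat quotient of $\cD_P$ is algebraic, and its volume for the canonical bundle is a positive integer~\cite{Mum}.
The canonical metric of $\cD_P$ is at most a bounded multiple of the metric induced from $\cD$, as one sees by comparing curvatures.
Hence $\vol(\Delta\backslash\cY)\geq c^{-1}$.

Put $\cK=\cK_H\cK_j$ and let $\Delta_0\subset\Delta$ be the subgroup acting trivially on $\cY$.
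The components of the image of $\cY\times B_s$ in $\Sh_\cK$ correspond to the double cosets $\Delta h\cK$ which meet $B_s$.
Such a component has volume
\[ \vol\bigl((\Delta\cap h\cK h^{-1})\backslash\cY\bigr)=\vol(\Delta\backslash\cY)\cdot|\Delta_0\backslash\Delta h\cK/\cK|. \]
As $\Delta_0$ fixes $z_0$, Lemma~\ref{lem:count}(ii) shows that the total volume is $\gg q^{(\alpha+2)s}$.
This contradicts Proposition~\ref{prop:zero}.
\end{proof}

\begin{lemma}\label{lem:near}
For large $t$ there is a simple ideal $\fd\subset\fp\otimes\Q_\ell$, contained in $\mathfrak{sl}(\VV_\lambda)$, whose unit ball is within $q^{ct-j}$ of $\fh$.
\end{lemma}

\begin{proof}
Replace $\delta$ by a power which preserves every simple ideal of $\fp\otimes\Q_\ell$.
Choose $\fd$ on which it has a non-unit eigenvalue.
Since $\delta$ is integral away from $\lambda$, we have $\fd\subset\mathfrak{sl}(\VV_\lambda)$.
Let $D$ be the corresponding subgroup of $P_{\Q_\ell}$.

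The $\ell$-adic closure $\bar\Delta$ contains an open subgroup of $P(\Q_\ell)$, because the monodromy group is Zariski dense in the semisimple group $P$.
Conjugating by powers of $\delta$, we see that $\bar\Delta$ contains a one-parameter unipotent subgroup of $D(\Q_\ell)$.
Let $D^+$ be the image in $D(\Q_\ell)$ of the points of its simply connected cover.
Every unbounded open subgroup of $D^+$ is the whole group~\cite{Pra}, so $D^+\subset\bar\Delta$.
The quotient $D(\Q_\ell)/D^+$ has bounded exponent.
Hence $\exp y\in\bar\Delta\cap\cK_0$ for all $y\in\fd$ with $\|y\|\leq c^{-1}$.

The image of $\cY$ in $\Sh$ has volume at least $1$.
So by Proposition~\ref{prop:zero},
\[ [\Delta\cap\cK_0:\Delta\cap\cK_H\cK_j]\leq q^{ct}. \]
Therefore $\exp(ay)\in\cK_H\cK_j$ for some positive integer $a\leq q^{ct}$.
Raise this to a fixed power and take logarithms: $ay$ is within $q^{c-j}$ of $\fh$.
Dividing by $a$ gives the result.
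\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spin}]
A $\Q$-simple factor of $P$ centralised by $M$ would be compact over $\R$, so the monodromy group would have finite image in it.
Hence there is no such factor, and $[\fm,\fd]\neq0$.

Let $t\to\infty$.
By Lemma~\ref{lem:near} and the compactness of Grassmannians over $\Q_\ell$, a subsequence of the spaces $[\fm,\fd]$ converges to a non-zero $\fm$-stable subspace of $\fh$.
It lies in $[\fm,\mathfrak{sl}(\VV_\lambda)]$, so it has no $\fm$-invariants and is not contained in $\fo_\lambda$.
Take its $E_\lambda$-span and contract with a suitable linear form on $\End S$.
We obtain a non-zero $\fm$-stable subspace of either $\fs$ or $U$.

Both $\fs$ and $U$ are irreducible under $\fs\subset\fm\otimes E_\lambda$, and $\fs=[U,U]$.
So in either case $\fs$ is an ideal of $\fm\otimes E_\lambda$.
The complementary ideal commutes with $G_\ell^\circ$, so it is central by (F1).
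Now apply (F4).
\end{proof}

\section{Some examples}\label{sec:ex}

In both families below, Serre's specialisation argument (see~\cite{Noot95}) provides members over number fields whose monodromy group is that of the generic fibre.

\subsection*{Example 1: Exterior powers}
Let $k$ be an imaginary quadratic field and $m\geq3$ odd.
Take a Hermitian $k$-space of signature $(2m-1,1)$ and determinant $-1$.
Its $m$-th exterior power descends to a symplectic $\Q$-representation of the special unitary group.
This gives a family of abelian varieties with $2g=\binom{2m}{m}$, generic endomorphism ring $\Z$ and Mumford--Tate group of rank $2m$.
The reflex field is $k$.
So case (b) cannot be removed from Theorem~\ref{thm:Z}.

\subsection*{Example 2: Even spin groups}
Take the Kuga--Satake family of a rational quadratic space of signature $(2r-2,2)$.
Its constituents are the two half-spin representations, and its reflex field is $\Q$.
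So Theorem~\ref{thm:reflex} puts no restriction on $K$, which explains the exception in Theorem~\ref{thm:Q}.
A rational reflection acts on the base and interchanges the two constituents.
Weil restriction to the quotient of the base by this involution gives a family as in Theorem~\ref{thm:spin}.

\begin{thebibliography}{99}
\bibitem{And} Y.~André, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992).
\bibitem{BP} E.~Bombieri and J.~Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989).
\bibitem{Charles} F.~Charles, Birational boundedness for holomorphic symplectic varieties, Zarhin's trick for K3 surfaces, and the Tate conjecture, \emph{Ann. of Math.} 184 (2016).
\bibitem{CEJ} E.~Costa, A.-S.~Elsenhans and J.~Jahnel, On the distribution of the Picard ranks of the reductions of a K3 surface, \emph{Res. Number Theory} 6 (2020).
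\bibitem{Del} P.~Deligne, Variétés de Shimura, \emph{Proc. Sympos. Pure Math.} 33, part 2 (1979).
\bibitem{Dem} J.-P.~Demailly, Estimations $L^2$ pour l'opérateur $\bar\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète, \emph{Ann. Sci. ENS} 15 (1982).
\bibitem{Dodson} B.~Dodson, On the Mumford--Tate group of an abelian variety with complex multiplication, \emph{J. Algebra} 111 (1987).
\bibitem{EY} B.~Edixhoven and A.~Yafaev, Subvarieties of Shimura varieties, \emph{Ann. of Math.} 157 (2003).
\bibitem{GH} W.~Gajda and M.~Hindry, Remarks on a theorem of Pink in presence of bad reduction, preprint.
\bibitem{HB} D.~R.~Heath-Brown, The density of rational points on curves and surfaces, \emph{Ann. of Math.} 155 (2002).
\bibitem{Khare} C.~Khare, Compatible systems of mod $p$ Galois representations and Hecke characters, \emph{Math. Res. Lett.} 10 (2003).
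\bibitem{Kisin} M.~Kisin, Integral models for Shimura varieties of abelian type, \emph{J. Amer. Math. Soc.} 23 (2010).
\bibitem{LP95} M.~Larsen and R.~Pink, Abelian varieties, $\ell$-adic representations, and $\ell$-independence, \emph{Math. Ann.} 302 (1995).
\bibitem{LP97} M.~Larsen and R.~Pink, A connectedness criterion for $\ell$-adic Galois representations, \emph{Israel J. Math.} 97 (1997).
\bibitem{Moo} B.~Moonen, Linearity properties of Shimura varieties I, \emph{J. Algebraic Geom.} 7 (1998).
\bibitem{Mum} D.~Mumford, Hirzebruch's proportionality theorem in the non-compact case, \emph{Invent. Math.} 42 (1977).
\bibitem{Noot95} R.~Noot, Abelian varieties---Galois representation and properties of ordinary reduction, \emph{Compositio Math.} 97 (1995).
\bibitem{Noot} R.~Noot, Abelian varieties with $\ell$-adic Galois representation of Mumford's type, \emph{J. reine angew. Math.} 519 (2000).
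\bibitem{Orr} M.~Orr, Lower bounds for ranks of Mumford--Tate groups, \emph{Bull. Soc. Math. France} 143 (2015).
\bibitem{Phil} P.~Philippon, Lemmes de zéros dans les groupes algébriques commutatifs, \emph{Bull. Soc. Math. France} 114 (1986).
\bibitem{Pink} R.~Pink, $\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture, \emph{J. reine angew. Math.} 495 (1998).
\bibitem{PlR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem{Pra} G.~Prasad, Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits, \emph{Bull. Soc. Math. France} 110 (1982).
\bibitem{PrR} G.~Prasad and A.~Rapinchuk, Existence of irreducible $\R$-regular elements in Zariski-dense subgroups, \emph{Math. Res. Lett.} 10 (2003).
\bibitem{Vasiu} A.~Vasiu, Some cases of the Mumford--Tate conjecture and Shimura varieties, \emph{Indiana Univ. Math. J.} 57 (2008).
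\bibitem{Win} J.-P.~Wintenberger, Démonstration d'une conjecture de Lang dans des cas particuliers, \emph{J. reine angew. Math.} 553 (2002).
\end{thebibliography}

\end{document}
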